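\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{thm}

\def\Ann{\mathsf{Ann}}
\def\ca{\mathsf{ca}}
\def\lcm{\underline{\mathsf{CM}}}
\def\Cl{\operatorname{Cl}}
\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\Pic{\operatorname{Pic}}
\def\spec{\operatorname{Spec}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\OO{\mathcal{O}}
\def\ZZ{\mathbb{Z}}
\def\oR{\overline{R}}

\begin{document}
\title{Surface singularities of countable Cohen--Macaulay representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a two-dimensional complete Cohen--Macaulay local ring whose residue field is uncountable, algebraically closed and of characteristic zero.
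We prove that $R$ has countable CM-representation type if and only if it is the ring of invariants of a finite group acting on a chain of planes.
This is the countable counterpart of the theorem of Herzog, Auslander and Esnault.
We deduce that countable type implies bounded type for these rings, and that a question of Schreyer has an affirmative answer for domains.
We also compute the annihilator of the stable category of a chain of planes.
\end{abstract}
\maketitle

\section{Introduction}

In this paper $k$ is an uncountable algebraically closed field of characteristic zero.
A \emph{surface singularity} is a two-dimensional complete Cohen--Macaulay local $k$-algebra with residue field $k$.
Our purpose is to find all surface singularities of \emph{countable CM-representation type} (briefly, \emph{countable type}), that is, those with at most countably many isomorphism classes of indecomposable maximal Cohen--Macaulay modules.
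For $n\ge1$ the \emph{chain of $n$ planes} is the ring
$$
P_n=k[[x_0,\dots,x_n]]/(x_ix_j : |i-j|\ge2).
$$
Thus $P_1$ is regular and $P_2$ is the hypersurface $(A_\infty)$.
The main result is the following.

\begin{thm}\label{main}
The following conditions on a surface singularity $R$ are equivalent.
\begin{enumerate}[\rm(1)]
\item $R$ has countable CM-representation type.
\item $R\cong P_n^G$ for some $n\ge1$ and some finite group $G$ of $k$-algebra automorphisms of $P_n$.
\item $R$ is nodal, its normalization is a product of quotient singularities $k[[x,y]]^{G_i}$, each of the curves $C_i$ is empty, smooth or a node, and at least one $C_i$ is not a node.
\end{enumerate}
\end{thm}

\noindent
Here \emph{nodal} means reduced with at worst nodes in codimension one.
Each $G_i$ is a finite subgroup of $\GL_2(k)$ without pseudo-reflections, and $C_i$ is the reduced union of the curves in $\spec k[[x,y]]$ which lie over the non-normal locus of $R$.
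In the language of \cite{KM}, condition (3) says that $R$ is nodal and that its normalization, with the conductor as boundary, is log canonical and has a purely log terminal component.

The second result describes the modules.
Put $T_i=k[[x_{i-1},x_i]]$.
For $1\le p\le q\le n$ and $a=(a_p,\dots,a_{q-1})\in\ZZ^{q-p}$, we call the $P_n$-module
$$
M(p,q;a)=\Big\{(f_i)\in\prod_{i=p}^qT_i\ \Big|\ f_{i+1}(x_i,0)=x_i^{a_i}f_i(0,x_i)\text{ for }p\le i<q\Big\}
$$
a \emph{string}.

\begin{thm}\label{modules}
Let $R$ be a surface singularity of countable type, and write $R=P_n^G$.
Every indecomposable maximal Cohen--Macaulay $R$-module is a direct summand of a string, viewed as an $R$-module.
In particular the multiplicities of these modules are bounded, that is, $R$ has bounded CM-representation type.
\end{thm}

Let us place these theorems in the literature.
By Herzog \cite{H}, Auslander \cite{A} and Esnault \cite{E}, the complex surface singularities of finite type are the quotient singularities.
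They are the rings with $n=1$ in Theorem \ref{main}.
Buchweitz, Greuel and Schreyer \cite{BGS} showed that the hypersurfaces of countably infinite type are $(A_\infty)$ and $(D_\infty)$.
These have bounded type; see \cite[Chapter 17]{LW}.
Schreyer \cite[Section 7]{S} raised the classification problem for other rings, and asked whether every surface singularity of countably infinite type is a finite quotient of one of these two hypersurfaces.
Huneke and Leuschke \cite{HL} proved that countable type forces the singular locus to have dimension at most one.
Burban and Drozd \cite{BD} translated the study of modules over non-normal surfaces into matrix problems, and answered Schreyer's question in the negative by gluing planes in a chain.
Theorem \ref{main} says that, up to finite quotients, there are no further examples.
Its proof also shows that Schreyer's expectation is correct for irreducible surfaces.

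\begin{cor}\label{domain}
A surface singularity which is a non-normal domain has countable type if and only if it is the ring of invariants of a finite group acting on $k[[x,y,z]]/(xy)$.
\end{cor}

Our starting point was the work of Kimura \cite{K}.
He determined the radical of the annihilator $\Ann(\lcm(R))$ of the stable category of maximal Cohen--Macaulay modules, and computed the ideal itself for $(A_\infty)$ and $(D_\infty)$ in dimensions one and two.
His treatment of countable type rests on the lists of rings and modules available for hypersurfaces.
Theorems \ref{main} and \ref{modules} supply the corresponding description for all surfaces, and Corollary \ref{ann} extends his computation from $P_2$ to every $P_n$.

The countability of $P_n$ is due to \cite{BD}, and the passage to invariants is Herzog's argument; we include short proofs of both.
The new part of Theorem \ref{main} is the necessity of (2) and (3).
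The idea is that a gluing of modules along a double curve can record a flag on that curve to any prescribed order.
Countable type then limits the number of orbits on spaces of such flags, and a dimension count leaves only smooth curves and nodes.

Section 2 fixes notation and explains how modules are glued.
Section 3 deals with chains of planes.
In Section 4 we construct uncountable families of modules, and in Section 5 we prove the results stated above.

\section{Gluing maximal Cohen--Macaulay modules}

This section collects the notation and two tools used in the rest of the paper.

\begin{conv}\label{conv}
Let $R$ be a surface singularity. We abbreviate maximal Cohen--Macaulay to MCM.

(1) Fix a Noether normalization $A\subseteq R$ and put $(-)^*=\Hom_A(-,A)$.
A finitely generated module is MCM if and only if it is free over $A$.
Hence $M^{**}$ is MCM for every finitely generated $M$, and a homomorphism between MCM modules defined on the punctured spectrum extends uniquely.
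By the Krull--Schmidt theorem, $R$ has countable type if and only if it has only countably many MCM modules up to isomorphism.

(2) Let $R$ be reduced.
Its normalization $\oR$ is a finite product of normal surface singularities, the \emph{components} of $R$.
Let $\Sigma$ be the finite set of height one primes $\p$ such that $R_\p$ is not normal.
For $\p\in\Sigma$, let $K_\p$ be the residue field of $R_\p$, let $J_\p$ be the Jacobson radical of $\oR_\p$, and put $E_\p=\oR_\p/J_\p$.
A \emph{branch} is a prime $b$ of $\oR$ lying over some $\p\in\Sigma$.
Its residue field is denoted by $K_b$, so that $E_\p=\prod_{b\mid\p}K_b$.
The fields $K_\p$ and $K_b$ are Laurent series fields over $k$, whose valuation rings $\OO_\p$ and $\OO_b$ are the integral closures of $R/\p$.
For an $\oR$-module $N$ we put $N(b)=N\otimes_{\oR}K_b$.

(3) We call $R$ \emph{nodal} if it is reduced, and $J_\p=\p R_\p$ and $\dim_{K_\p}E_\p=2$ for all $\p\in\Sigma$.
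In this case $\p$ is an \emph{edge} if $E_\p=K_\p\times K_\p$, and a \emph{fold} if $E_\p$ is a field.
The \emph{graph} of $R$ has the components as vertices, and an edge joins the components containing its two branches.
Loops and multiple edges are allowed.

(4) Let $B$ be a finite-dimensional commutative $k$-algebra.
A \emph{flag} in $B^r$ is a translate of the standard chain $\Phi=(B\subset B^2\subset\dots\subset B^r)$ by an element of $\GL_r(B)$.
The flags form an irreducible $k$-variety of dimension $\binom r2\dim_kB$.
As $k$ is uncountable, a variety is not a countable union of subvarieties of smaller dimension.
In particular, if $\dim_kB\ge3$, then every nonempty open set of flags in $B^3$ meets uncountably many $\GL_3(k)$-orbits, because the orbits have dimension at most $8$.
\end{conv}

The first lemma is standard; part (1) goes back to \cite{H}.

\begin{lem}\label{transfer}
Let $R\to S$ be a finite homomorphism of surface singularities.
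\begin{enumerate}[\rm(1)]
\item If it is a split monomorphism of $R$-modules, then every MCM $R$-module is a direct summand of an MCM $S$-module.
\item Suppose that it is \'etale over the punctured spectrum of $R$, or that $R$ is reduced and $S$ is a component of $R$.
If $R$ has countable type, then so does $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An MCM $R$-module $M$ is a direct summand of $(S\otimes_RM)^{**}$.

(2) Let $N$ be an MCM $S$-module; it is also MCM over $R$.
In the first case the multiplication $S\otimes_RN\to N$ splits $S$-linearly on the punctured spectrum.
So $N$ is a direct summand of $(S\otimes_RN)^{**}$, which depends only on the $R$-module $N$ and has finitely many direct summands up to isomorphism.
In the second case every $R$-linear map between torsion-free $S$-modules is $S$-linear.
\end{proof}

Let $R$ be reduced.
A \emph{gluing datum} consists of an MCM $\oR$-module $N$ and, for each $\p\in\Sigma$, an $R_\p$-submodule $U_\p\subseteq N_\p$ with $\oR_\p U_\p=N_\p$.
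Morphisms are $\oR$-linear maps respecting these submodules.
The next lemma is a form of the description by triples in \cite{BD}.

\begin{lem}\label{glue}
The functor sending $(N,(U_\p))$ to $M=\{z\in N\mid z/1\in U_\p\text{ for all }\p\in\Sigma\}$ is an equivalence from gluing data to MCM $R$-modules.
\end{lem}

\begin{proof}
The conductor annihilates $N_\p/U_\p$, so this module has finite length over $R_\p$.
As $N/M$ embeds in $\bigoplus_\p N_\p/U_\p$, it has positive depth, and $M$ is MCM.
Localizing gives $M_\p=U_\p$ for $\p\in\Sigma$, and $M$ agrees with $N$ at the other nonmaximal primes.
Conversely, an MCM module $M$ is torsion-free and gives, functorially, the datum $((\oR M)^{**},(M_\p))$.
The two constructions are mutually inverse on the punctured spectrum, and hence everywhere.
\end{proof}

If $J_\p=\p R_\p$, then $U_\p$ contains $J_\p N_\p$.
To give $U_\p$ is then to give a $K_\p$-subspace
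$$
V_\p\subseteq\bigoplus_{b\mid\p}N(b)
$$
which spans the right-hand side over $E_\p$.
For nodal $R$, Lemma \ref{glue} applied to the module $R$ gives
\begin{equation}\label{ring}
R=\{f\in\oR\mid\text{the image of $f$ in $E_\p$ lies in $K_\p$ for all }\p\in\Sigma\}.
\end{equation}
Since $R$ has no nontrivial idempotents, its graph is connected.

\section{Chains of planes}

The ring $P_n$ is the string $M(1,n;0)$.
It is a nodal surface singularity with components $T_1,\dots,T_n$.
It has no folds, and its edges are the $x_i$-axes for $1\le i<n$.
Put $K_i=k((x_i))$.
A gluing datum consists of free $T_i$-modules $F_i$ and subspaces
$$
V_i\subseteq(F_i\otimes K_i)\oplus(F_{i+1}\otimes K_i)\qquad(1\le i<n)
$$
which project onto both summands.
For $M(p,q;a)$ one has $V_i=K_i\cdot(1,x_i^{a_i})$ when $p\le i<q$.

To a string $M(p,n;a)$ ending at $n$ we attach the word $(a_{n-1},\dots,a_p,a_{p-1})$ with $a_{p-1}=-\infty$.
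We order such strings by comparing their words lexicographically.

\begin{lem}\label{compare}
If $X\ge Y$ are strings ending at $n$, then there is a homomorphism $X\to Y$ which is the identity on $T_n$.
\end{lem}

\begin{proof}
We may assume that the words $a$ of $X$ and $b$ of $Y$ differ.
Let $j$ be the largest index with $a_j\ne b_j$, so that $a_j>b_j$.
Take the identity on $T_i$ for $i>j$ and zero for $i<j$.
On $T_j$ take multiplication by $x_j^{a_j-b_j}$, or zero if $b_j=-\infty$.
This map sends $X$ into $Y$, since $x_j$ vanishes on the $x_{j-1}$-axis.
\end{proof}

\begin{prop}\label{strings}
Every MCM $P_n$-module is a direct sum of strings.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear.
Consider a gluing datum for $P_{n+1}$.
Its restriction $X$ to the first $n$ planes is a direct sum of strings.
The strings ending at $n$, listed in increasing order, give a basis of $F_n$.

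Put $t=x_n$ and $L=F_n/x_{n-1}F_n$, a free $k[[t]]$-module.
We claim that every element of $\GL(L)$ which is upper triangular modulo $t$ is induced by an automorphism of $X$.
Diagonal matrices over $k$ come from scalars on the summands, and upper triangular elementary matrices over $k$ come from Lemma \ref{compare}.
A matrix $1+tZ$ with $Z$ over $k[[t]]$ defines an automorphism of $F_n$ which is the identity on the $x_{n-1}$-axis, so it extends by the identity on the other planes.
These matrices generate the group in question, which proves the claim.

Let $U=\{w\mid(0,w)\in V_n\}$.
Choose a basis of $F_{n+1}$ a part of which spans $U$ over $K_n$.
Then $V_n$ is determined by a surjective linear map
$$
\Theta:F_n\otimes K_n\longrightarrow(F_{n+1}\otimes K_n)/U,
$$
which we regard as a matrix.
By changing the basis of $F_{n+1}$ we may perform all invertible row operations over $k[[t]]$.
By the claim we may add $k[[t]]$-multiples of a column to later columns, and $tk[[t]]$-multiples to earlier columns, without disturbing $V_1,\dots,V_{n-1}$.

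Among the entries of least valuation choose a leftmost one.
The permitted operations clear the rest of its column and its row, and turn it into a power of $t$.
Repeat this with the remaining rows and columns.
In the end $V_n$ is spanned by vectors of the forms $(e,0)$, $(0,e')$ and $(e,t^ae')$, in which each basis vector $e$ of $F_n$ and $e'$ of $F_{n+1}$ occurs exactly once.
So the datum is a direct sum of strings.
\end{proof}

Recall from \cite{K} that $\Ann(\lcm(R))$ consists of the elements whose action on every MCM module factors through a free module.
It lies in the cohomology annihilator $\ca(R)$, and $\ca(R)$ lies in every singular prime.
For chains of planes these ideals can now be found exactly; the case $n=2$ is \cite[Proposition 3.3(2)]{K}.

\begin{cor}\label{ann}
For $n\ge2$ one has
$$
\Ann(\lcm(P_n))=\ca(P_n)=(x_0,x_n)+(x_{i-1}x_i : 1<i<n).
$$
\end{cor}

\begin{proof}
Put $\ell_i=x_i$ for $i>1$, put $r_i=x_{i-1}$ for $i<n$, and put $\ell_1=r_n=1$.
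The ideal on the right is the radical ideal of the singular locus, and is generated by the elements $\ell_ir_i$.
It suffices to show that multiplication by $\ell_ir_i$ on a string $X$ factors through the string $P_n$.
Since $\ell_ir_i$ vanishes off the $i$th plane, we may assume that $X$ involves $T_i$.

Lemma \ref{compare} gives a map $\lambda$, in one direction or the other, between the restrictions of $X$ and $P_n$ to the planes $1,\dots,i$, which is the identity on $T_i$.
By symmetry there is such a map $\rho$ on the planes $i,\dots,n$.
If the directions agree, glue $\lambda$ and $\rho$, and in the opposite direction take $\ell_ir_i$ on $T_i$ and zero elsewhere.
If they differ, extend $r_i\lambda$ and $\ell_i\rho$ by zero.
In both cases the composite $X\to P_n\to X$ is $\ell_ir_i$.
\end{proof}

\section{Uncountable families}

In this section we derive restrictions on a surface singularity of countable type.
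Put $T=k[[x,y]]$, with maximal ideal $\n$.
We start with the normal case, where the usual argument with the canonical cover applies.

\begin{prop}\label{normal}
A normal surface singularity $S$ of countable type is isomorphic to $T^G$ for a finite subgroup $G\subset\GL_2(k)$ without pseudo-reflections.
\end{prop}

\begin{proof}
Reflexive modules of rank one are MCM, so the class group $\Cl(S)$ is countable.
Let $Y\to\spec S$ be a resolution with exceptional curve $Z$, and suppose $H^1(Y,\OO_Y)\ne0$.
By the theorem on formal functions, $H^1(mZ,\OO_{mZ})\neq0$ for some $m$.
Then the algebraic group $\Pic^0(mZ)$ has positive dimension, and so uncountably many points.
Each of them lifts to all thickenings of the curve $mZ$, and hence to $Y$ by Grothendieck's existence theorem.
The lifts have degree zero on each component of $Z$.
Such line bundles inject into $\Cl(S)$, because the intersection form is negative definite.
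This contradiction shows that $S$ is a rational singularity.

Now $\Cl(S)$ is finite by \cite[Proposition 17.1]{L}.
The cyclic cover $S'$ attached to the canonical class is a normal Gorenstein surface singularity, \'etale over the punctured spectrum of $S$.
It has countable type by Lemma \ref{transfer}(2), so it is rational by the first paragraph.
Thus $S'$ is regular or a rational double point, that is, $S'\cong T^H$ with $H\subset\operatorname{SL}_2(k)$ finite.
Therefore $T$ is finite over $S$ and \'etale over its punctured spectrum.
The punctured spectrum of $T$ is simply connected by purity of the branch locus, so this cover is Galois.
Linearizing the action of its Galois group gives the assertion.
\end{proof}

\begin{prop}\label{nodal}
A surface singularity $R$ of countable type is nodal, and its graph is a tree.
\end{prop}

\begin{proof}
The singular locus has dimension at most one by \cite[Theorem 1.3]{HL}.
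Being Cohen--Macaulay, $R$ is therefore reduced.
Fix $\p\in\Sigma$ and drop the subscript from $J_\p,K_\p,E_\p,\OO_\p$.
In Steps 1 and 2 our gluing data have $U_{\p'}=N_{\p'}$ for $\p'\ne\p$.

\emph{Step 1: $J=\p R_\p$.}
Otherwise there is a largest $j\ge1$ with $J^j\not\subseteq R_\p$.
Take $z\in J^j\setminus R_\p$.
Its class $[z]$ in $\oR_\p/R_\p$ is killed by $\p$, so it spans a copy of $K$.
The set
$$
\mathfrak a=\{c\in K\mid c[z]\text{ lies in the image of }\oR\}
$$
is a finitely generated $R/\p$-module.
Dividing $z$ by a high power of a nonunit of $R$ outside $\p$, we may assume that all nonzero elements of $\mathfrak a$ have positive valuation.

For $\lambda\in k$ consider the datum $N=\oR$, $U_\p=(1+\lambda z)R_\p$.
If the data for $\mu$ and $\lambda$ are isomorphic, there are $u\in\oR^\times$ and $r\in R_\p^\times$ with
$$
u=r(1+\lambda z)(1+\mu z)^{-1}\equiv r+(\lambda-\mu)rz\pmod{J^{j+1}}.
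$$
Hence $(\lambda-\mu)\bar r\in\mathfrak a$, where $\bar r\in K$ is the residue of $r$.
But $\bar r$ is the image of $u$ in $E$, so $\bar r$ and $\bar r^{-1}$ are integral over $R/\p$.
Thus $\bar r$ has valuation zero, and $\lambda=\mu$.
This gives uncountably many modules, a contradiction.

\emph{Step 2: $\dim_KE=2$.}
The dimension is at least two, as $R_\p$ is not normal.
Suppose it is at least three, and put $\OO_E=\prod_{b\mid\p}\OO_b$ and $L=\OO_E^3$.
For $g\in\GL_3(E)$ consider the datum $N=\oR^3$, $V_\p=g^{-1}K^3$.
If $u\in\GL_3(\oR)$ is an isomorphism between the data for $g$ and $g'$, then $g'ug^{-1}$ lies in $\GL_3(K)$ and carries $gL$ to $g'L$.
So it is enough to find uncountably many $\GL_3(K)$-orbits of lattices $gL$.

Let $t$ be a uniformizer of $\OO$ and put $B=\OO_E/t\OO_E$, so that $\dim_kB\ge3$.
Consider the flags $W_1\subset W_2\subset B^3$ with $W_2\cap k^3=0$.
They form an open set.
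It is nonempty, since $W_2$ may be the kernel of a linear form $(1,\beta,\beta')$ with $k$-linearly independent entries.
Lift a basis adapted to such a flag to a basis $w_1,w_2,w_3$ of $L$, and put
$$
\Lambda=\OO_Et^{-2}w_1\oplus\OO_Et^{-1}w_2\oplus\OO_Ew_3.
$$
Then $W_1$ and $W_2$ are the images of $L\cap t^2\Lambda$ and $L\cap t\Lambda$ in $L/tL$.
The condition $W_2\cap k^3=0$ therefore gives $\Lambda\cap K^3=\OO^3$.
An element of $\GL_3(K)$ carrying one such lattice to another thus lies in $\GL_3(\OO)$, and its reduction in $\GL_3(k)$ carries the first flag to the second.
Convention \ref{conv}(4) now gives uncountably many orbits.

\emph{Step 3: the graph has no cycle.}
Suppose that an edge $\p$ lies on a cycle.
For $\lambda\in k^\times$ take $N=\oR$, $V_\p=K_\p\cdot(1,\lambda)$, and $V_{\p'}=K_{\p'}\subset E_{\p'}$ for $\p'\ne\p$.
An isomorphism between two of these data is a unit of $\oR$.
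Its constant terms on the components agree across every edge other than $\p$.
Going around the cycle, they also agree across $\p$.
So $\lambda$ is an invariant of the module, a contradiction.
\end{proof}

The next lemma is the linear algebra behind the condition on the curves $C_i$.
Let $C\subset\spec T$ be a nonempty reduced curve, and let $D$ be the normalization of its coordinate ring.
Given an integer $r$ and a quotient $B=D/I$, a \emph{flagged module} is a finitely generated free $T$-module $F$ together with a chain $W_1\subseteq\dots\subseteq W_r$ of $B$-submodules of $F\otimes_TB$.
Morphisms are $T$-linear maps respecting the chains.
Idempotents split and endomorphism rings are module-finite over $T$, so the Krull--Schmidt theorem holds for flagged modules.

\begin{lem}\label{flags}
Suppose that $C$ is neither smooth nor a node.
Then there are $r$ and $I\in\{\n D,\n^2D\}$ such that the flags in $B^r$ define uncountably many nonisomorphic flagged modules with $F=T^r$.
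\end{lem}

\begin{proof}
If $C$ has multiplicity at least three, take $I=\n D$ and $r=3$.
Then $\dim_kB\ge3$ and $\GL_3(T)$ acts through $\GL_3(k)$, so Convention \ref{conv}(4) applies.

Otherwise $C$ is $y^2=x^l$ in suitable coordinates, with $l\ge3$.
Take $r=8$, and let $k[\varepsilon]$ be the ring of dual numbers.
To an $8\times8$ matrix $Z$ over $k$ we attach a flag as follows.
\begin{itemize}
\item If $l$ is odd, take $I=\n D$. Then $B=k[\varepsilon]$ and the image of $T$ is $k$. Use the flag $(1+\varepsilon Z)\Phi$.
\item If $l$ is even, take $I=\n^2D$. Then $B=k[\varepsilon]\times k[\varepsilon]$ and the image of $T$ is the diagonal. Use the flag $(\Phi,(1+\varepsilon Z)\Phi)$.
\end{itemize}
In both cases, if $Z$ and $Z'$ give isomorphic flagged modules, there is an upper triangular $g\in\GL_8(k)$ such that $gZg^{-1}-Z'$ is upper triangular.

Divide the matrices into $2\times2$ blocks, and use only those $Z$ whose blocks vanish except for $Z_{21},Z_{32},Z_{43}$.
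They form a space of dimension $12$.
The relation above implies $Z'_{j+1,j}=g_{j+1}Z_{j+1,j}g_j^{-1}$, where $g_1,\dots,g_4$ are the diagonal blocks of $g$.
These quadruples of triangular blocks form a group of dimension $12$ in which the scalars act trivially.
Its orbits have dimension at most $11$, so there are uncountably many of them.
\end{proof}

We now transport these families to $R$. This is the central step.

\begin{prop}\label{curve}
Let $R$ be a surface singularity of countable type, and let $S=T^G$ be a component, with $G$ as in Proposition \ref{normal}.
Then the reduced curve $C\subset\spec T$ lying over the branches of $S$ is empty, smooth or a node.
\end{prop}

\begin{proof}
Suppose not, and take $D,I,B,r$ as in Lemma \ref{flags}.
Let $Q$ be the total ring of fractions of $D$.
The group $G$ acts on $D$, $B$ and $Q$.
It acts freely on the punctured spectrum of $T$, so $Q$ is a $G$-Galois algebra over $\prod_bK_b$, where $b$ runs over the branches of $S$.
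Fix a nonunit $s\in R$ outside all primes in $\Sigma$.
Let $X$ be the flagged module given by a flag in $B^r$.
We shall attach to it an integer $m$ and an MCM $R$-module $M$.

\emph{Step 1: descent to $S$.}
Lift the flag to $D^r$, and take the direct sum of its twists by all elements of $G$.
We obtain a free $T$-module $F$ of rank $\rho=r|G|$ with a semilinear $G$-action, and a $G$-stable chain
$$
Y_1\subset\dots\subset Y_r=Y:=F\otimes_TD
$$
of free direct summands, with $Y_j$ of rank $j|G|$.
Reduction modulo $I$ gives a flagged module $\widetilde X$ which has $X$ as a direct summand.

Put $N=F^G$, an MCM $S$-module.
By Galois descent, $T\otimes_SN\to F$ is an isomorphism on the punctured spectrum, and $QY_j$ is extended from subspaces $Y_{j,b}\subseteq N(b)$ of dimension $j|G|$.

\emph{Step 2: recording the chain in a lattice.}
Let $L_b\subset N(b)$ be the $\OO_b$-lattice spanned by the image of $N$.
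Choose a basis $v_{j,l}$ of $L_b$, with $1\le j\le r$ and $1\le l\le|G|$, such that the $v_{i,l}$ with $i\le j$ span $Y_{j,b}$.
For $m>0$ put
$$
\Lambda_b=\bigoplus_{j,l}\OO_b\,s^{m(2j-r-1)}v_{j,l},
$$
and let $\Lambda\subset F\otimes_TQ$ be the $D$-lattice generated by all the $\Lambda_b$.
In $s^{m(r-2j)}\Lambda$, the exponent of $s$ in front of $v_{i,l}$ is at most $-m$ for $i\le j$, and at least $m$ for $i>j$.
We may therefore fix $m$ so large that
$$
Y_j\subseteq s^{m(r-2j)}\Lambda\subseteq QY_j+IY\qquad(1\le j\le r).
$$
Since $Y\cap QY_j=Y_j$, it follows that
\begin{equation}\label{recover}
Y_j+IY=\big(Y\cap s^{m(r-2j)}\Lambda\big)+IY.
\end{equation}
Thus $F$, $\Lambda$ and $m$ determine $\widetilde X$.

\emph{Step 3: gluing.}
Take the module $N$ on $S$ and a free module of rank $\rho$ on every other component.
Let $b$ be a branch of $S$, lying over $\p\in\Sigma$.

If $\p$ is an edge, its second branch $b'$ lies on another component by Proposition \ref{nodal}.
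Let $V_\p$ be the graph of a $K_\p$-linear isomorphism $N(b)\to K_{b'}^\rho$ carrying $\Lambda_b$ onto $\OO_{b'}^\rho$.

If $\p$ is a fold, define a map $\sigma:N(b)\to N(b)$, semilinear for the nontrivial automorphism of $K_b/K_\p$, by
$$
\sigma(v_{j,l})=s^{m(r+1-2j)}v_{r+1-j,l}.
$$
As the image of $s$ lies in $K_\p$, we have $\sigma^2=1$. Also $\sigma(L_b)=\Lambda_b$.
Let $V_\p$ be the fixed space of $\sigma$, which spans $N(b)$ over $K_b$.

At the remaining primes of $\Sigma$ let $V_\p$ be the whole space.
Let $M$ be the module given by this datum.

\emph{Step 4: comparison.}
Suppose that $X$ and $X'$ lead to the same $m$ and to isomorphic modules $M$ and $M'$.
Lemma \ref{glue} gives an isomorphism of gluing data; let $\varphi:N\to N'$ be its part on $S$.
Then $\varphi(\Lambda_b)=\Lambda'_b$ for all $b$.
At an edge this holds because automorphisms of the neighboring free module preserve $\OO_{b'}^\rho$.
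At a fold it holds because $\varphi(L_b)=L'_b$ and $\varphi\sigma=\sigma'\varphi$.
The map $T\otimes_S\varphi$ extends from the punctured spectrum to an isomorphism $F\to F'$, which carries $Y$ to $Y'$ and $\Lambda$ to $\Lambda'$.
By \eqref{recover} we get $\widetilde X\cong\widetilde X'$.

There are only countably many possibilities for $m$ and for the isomorphism class of $M$, and hence for that of $\widetilde X$.
Each $\widetilde X$ has finitely many direct summands up to isomorphism.
So there are countably many $X$ up to isomorphism, contrary to Lemma \ref{flags}.
\end{proof}

\section{The classification}

Call a surface singularity $R$ \emph{admissible} if it is nodal, its components are quotient singularities $S_i=T^{G_i}$, and each $C_i$ is empty, smooth or a node.
Section 4 and Lemma \ref{transfer}(2) show that rings of countable type are admissible.
If $R$ is admissible and not normal, then no $C_i$ is empty, since the graph is connected.
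Let $G_i^0\subseteq G_i$ be the subgroup preserving each irreducible component of $C_i$. It has index at most two.

We first remove the folds, and the elements of $G_i\setminus G_i^0$, by a double cover.
The construction is modeled on the structure of semi-log-canonical surfaces \cite[Section 4]{KSB}.

\begin{lem}\label{cover}
Let $R$ be admissible and not normal.
There are a nodal surface singularity $R'$ without folds and an automorphism $\iota$ of $R'$ with $\iota^2=1$ such that the following hold.
\begin{enumerate}[\rm(1)]
\item $R=(R')^\iota$, and $R'$ is \'etale over the punctured spectrum of $R$.
\item The components of $R'$ are the rings $T^{G_i^0}$, each occurring once or twice. Such a vertex has valence one if $C_i$ is smooth, and two if $C_i$ is a node.
\item Either $\iota=1$, or $\iota$ fixes no branch of $R'$.
\end{enumerate}
\end{lem}

\begin{proof}
If $R$ has no folds and $G_i^0=G_i$ for all $i$, take $R'=R$ and $\iota=1$. Assume that this is not the case.

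If $G_i^0=G_i$, put $S_i'=S_i\times S_i$ and let $\iota$ exchange the factors.
Otherwise put $S_i'=T^{G_i^0}$ and let $\iota$ act as the generator of $G_i/G_i^0$.
In both cases $S_i'$ is a double cover of $S_i$, \'etale on the punctured spectrum.
Every branch $b$ has two preimages $b^+,b^-$, which have residue field $K_b$ and are exchanged by $\iota$.
Let $R'$ consist of the $f\in\prod S_i'$ whose values in the residue fields satisfy
\begin{align*}
f(b^+)&=f(c^+),\quad f(b^-)=f(c^-)&&\text{for each edge, with branches $b,c$,}\\
f(b^-)&=\tau_b f(b^+)&&\text{for each fold $\p$, with branch $b$.}
\end{align*}
Here $\tau_b$ is the nontrivial automorphism of $K_b/K_\p$.

This is an $\iota$-stable finite $R$-algebra, and $(R')^\iota=R$ by \eqref{ring}.
The quotient $(\prod S_i')/R'$ embeds in a direct sum of fields $K_b$, so $R'$ is Cohen--Macaulay.
Localizing the defining conditions shows that $R'$ has normalization $\prod S_i'$, and that its singularities in codimension one are nodes joining the indicated pairs of branches.
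The graph of $R$ is connected, so $\iota$ permutes the connected components of the graph of $R'$ transitively.
By our assumption $\iota$ fixes a vertex or an edge.
Hence this graph is connected and $R'$ is local.

For $\p\in\Sigma$, the quotient of $R'_\p$ by its Jacobson radical is $K_\p\times K_\p$ or $K_b$, and $\iota$ induces its nontrivial $K_\p$-automorphism.
Thus $\iota$ acts with trivial inertia on the whole punctured spectrum, which gives (1).
Assertions (2) and (3) hold by construction.
\end{proof}

\begin{prop}\label{quotient}
In Lemma \ref{cover}, suppose that the graph of $R'$ is a path with $n$ vertices.
Then $R\cong P_n^G$ for a finite group $G$ of linear automorphisms of $P_n$.
\end{prop}

\begin{proof}
Let $R_1,\dots,R_n$ be the components of $R'$ in order; note that $n\ge2$.
If $\iota\ne1$, it reverses the path, since it does not fix the only branch of $R_1$.

\emph{Step 1: coordinates.}
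Each irreducible component of $C_i$ has an equation which is an eigenvector of $G_i^0$.
If $C_i$ is a node, the two equations generate $\n$.
If $C_i$ is smooth, we add a second eigenvector to obtain generators of $\n$.
We can thus write $R_j=k[[u_j,v_j]]^{H_j}$ with $H_j$ diagonal, in such a way that $v_j=0$ is glued to $R_{j-1}$ if $j>1$, and $u_j=0$ is glued to $R_{j+1}$ if $j<n$.

Having no pseudo-reflections, $H_j$ acts faithfully on each variable.
So, with $h_j=|H_j|$, the elements $u_j^{h_j}$ and $v_j^{h_j}$ are uniformizers on the images of the two axes.
We may replace $u_j$ by $u_j\phi(u_j^{h_j})$ for any unit power series $\phi$, and likewise $v_j$.
Since units have $h_j$th roots, both uniformizers can be prescribed arbitrarily.
In particular we can arrange that
\begin{equation}\label{match}
\text{the $j$th edge identifies $v_j^{h_j}$ with $u_{j+1}^{h_{j+1}}$}\qquad(1\le j<n).
\end{equation}

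If $\iota\ne1$, we make these choices starting from the middle.
For even $n$, choose a uniformizer on the middle edge which is an eigenvector of $\iota$.
For odd $n$, the middle component is $T^{G_i^0}$ with $G_i^0\ne G_i$.
There we take coordinates $u$ and $v=gu$ with $g\in G_i\setminus G_i^0$, so that $gv\in k^\times u$.
Then choose the coordinates on the left half so that \eqref{match} holds, transport them to the right half by $\iota$, and rescale by constants where \eqref{match} requires it.Now $\iota$ sends each invariant monomial $u_j^av_j^b$ to a scalar multiple of $v_{n+1-j}^au_{n+1-j}^b$.

\emph{Step 2: the diagonal group.}
Let $h$ be a common multiple of the $h_j$.
Embed $R_j$ in $T_j$ by $u_j=x_{j-1}^{h/h_j}$ and $v_j=x_j^{h/h_j}$.
By \eqref{ring} and \eqref{match}, we have $R'=P_n\cap\prod R_j$ inside $\prod T_j$.

Let $e_0,\dots,e_n$ be the standard basis of $\ZZ^{n+1}$, and put $\Pi_j=\ZZ e_{j-1}\oplus\ZZ e_j$.
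The monomials of $R_j$ are those monomials of $T_j$ whose exponents lie in a certain subgroup $\Gamma_j\subseteq\Pi_j$, and
$$
\Gamma_j\cap\ZZ e_{j-1}=h\ZZ e_{j-1},\qquad\Gamma_j\cap\ZZ e_j=h\ZZ e_j.
$$
We need the following fact.

\smallskip
$(*)$ Let $\chi_j:\Gamma_j\to k^\times$ be characters with $\chi_j(he_j)=\chi_{j+1}(he_j)$ for $1\le j<n$.
Then any extension of one $\chi_i$ to $\Pi_i$ extends to a character of $\ZZ^{n+1}$ which restricts to every $\chi_j$.
\smallskip

Indeed, once the character is defined on $\Pi_j$, its value at $e_j$ and $\chi_{j+1}$ define a character of $\ZZ e_j+\Gamma_{j+1}$.
This extends to $\Pi_{j+1}$ because $k^\times$ is divisible.
We proceed in this way to the right, and similarly to the left.

Let $H$ be the group of diagonal automorphisms of $P_n$ fixing $R'$ pointwise.
It is the group of characters of $\ZZ^{n+1}$ trivial on all $\Gamma_j$, and it is finite because $x_j^h\in R'$ for all $j$.
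By $(*)$ for the trivial characters, $H$ maps onto the character group of $\Pi_j/\Gamma_j$.
Hence $T_j^H=R_j$ for all $j$, and $P_n^H=R'$.
This finishes the proof if $\iota=1$.

\emph{Step 3: the involution.}
Let $\iota\ne1$.
By Step 1, $\iota$ maps the monomial of $R_j$ with exponent $\gamma$ to $\chi_j(\gamma)$ times the monomial with the reversed exponent, for some character $\chi_j$ of $\Gamma_j$.
These characters satisfy the hypothesis of $(*)$, since $\iota$ respects the gluing.
Let $\chi$ be a common extension.
The automorphism $\tilde\iota$ of $P_n$ given by $x_j\mapsto\chi(e_j)x_{n-j}$ restricts to $\iota$ on $R'$.
It normalizes $H$, and its square is diagonal and fixes $R'$, so lies in $H$.
The group $G$ generated by $H$ and $\tilde\iota$ is therefore finite, and $P_n^G=(R')^\iota=R$.
\end{proof}

We can now assemble the main results.

\begin{proof}[Proof of Theorems \ref{main} and \ref{modules}]
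(2)$\Rightarrow$(1).
The ring $P_n$ is finite over $R=P_n^G$, and averaging over $G$ splits the inclusion.
By Lemma \ref{transfer}(1), Proposition \ref{strings} and the Krull--Schmidt theorem, every indecomposable MCM $R$-module is a direct summand of a string.
There are countably many strings, so $R$ has countable type.
Moreover, every string is a submodule of $\prod_{i=1}^nT_i$, and the multiplicity of this $R$-module bounds those of all indecomposable MCM $R$-modules.
Theorem \ref{modules} thus follows from Theorem \ref{main}.

(1)$\Rightarrow$(3).
The ring $R$ is admissible by Lemma \ref{transfer}(2) and Propositions \ref{normal}, \ref{nodal} and \ref{curve}.
If it is normal, its only curve $C_1$ is empty.
Otherwise the ring $R'$ of Lemma \ref{cover} has countable type by Lemma \ref{transfer}(2).
Its graph is then a tree by Proposition \ref{nodal}.
This tree has an edge, and hence a vertex of valence one.
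By Lemma \ref{cover}(2), some $C_i$ is smooth.

(3)$\Rightarrow$(2).
If $R$ is normal, then $R=P_1^{G_1}$.
Otherwise some $C_i$ is smooth.
The graph of $R'$ is connected, all its vertices have valence at most two, and one has valence one.
So it is a path, and Proposition \ref{quotient} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{domain}]
The ring $k[[x,y,z]]/(xy)$ is $P_2$, so the ``if'' part is contained in Theorem \ref{main}.
Conversely, let $R$ be a non-normal domain of countable type.
It has a single component, and $C_1$ is smooth by Theorem \ref{main}.
The unique branch must lie over a fold.
Hence $R'$ has two components joined by one edge, and Proposition \ref{quotient} applies with $n=2$.
\end{proof}

\begin{rem}
The proof lists the non-normal rings of countable type concretely.
Each is a chain of components glued along branches, beginning with a cyclic quotient singularity for which $C_i$ is smooth.
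All the inner components are cyclic quotient singularities for which $C_i$ is a node.
The chain ends in one of three ways: with a second component for which $C_i$ is smooth, with a fold, or with a component for which $G_i$ exchanges the two irreducible components of the node $C_i$.
In the last two cases $G$ contains an element which reverses the chain $P_n$.
\end{rem}

\end{document}
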